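\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newtheorem{theointro}{Theorem}
\newtheorem*{defintro}{Definition}

\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Hir}{\mathbf{F}}
\newcommand{\cB}{\mathcal{B}}
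\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\actson}{\curvearrowright}

\title{Measure equivalence superrigidity of the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a countable algebraically closed field of arbitrary characteristic, and let $\Cr(k)$ be the group of birational transformations of the projective plane over $k$.

We prove that $\Cr(k)$ is superrigid for measure equivalence: every countable group measure equivalent to it has a quotient by a finite normal subgroup that contains $\Cr(k)$ with index at most $2$. Moreover, $\Cr(k)$ and $\Cr(k')$ are measure equivalent only when the fields $k$ and $k'$ are isomorphic. It follows that all free ergodic probability measure-preserving actions of $\Cr(k)$ are superrigid for orbit equivalence.

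A step in the proof is that $\Cr(k)$ acts amenably on the boundary of its infinite-dimensional hyperbolic space, once an explicit countable set has been removed.
\end{abstract}

\section{Introduction}

This paper determines the countable groups that are measure equivalent to a plane Cremona group over an algebraically closed field. They are the obvious ones, and in particular the ground field is an invariant of measure equivalence. We deduce a rigidity theorem for the ergodic actions of these groups.

\subsection{Cremona groups}

Throughout, $k$ and $k'$ are countable algebraically closed fields, and we write $K=k(x,y)$ and $K'=k'(x,y)$. The \emph{Cremona group} $\Cr(k)$ is the countable group of birational self-maps of $\bP^2_k$. We identify it with the group of $k$-automorphisms of $K$. A field isomorphism $K\to K'$ sends $k$ onto $k'$, because $k$ consists of the elements that have roots of all orders. In particular
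$$\Aut(K)=\Cr(k)\rtimes\Aut(k).$$

Since the work of Cantat \cite{Ca}, the Cremona group has been studied in parallel with mapping class groups and with $\mathrm{Out}(F_N)$. It acts on an infinite-dimensional hyperbolic space $\bH$, and this action led to the Tits alternative for its finitely generated subgroups \cite{Ca} and to its non-simplicity \cite{CL,Lo}. Several algebraic rigidity theorems are known over $\mathbb{C}$. D\'eserti showed that every automorphism of the complex Cremona group is inner up to a field automorphism \cite{De}. Cantat showed that its infinite Kazhdan subgroups are conjugate into $\PGL_3(\mathbb{C})$ \cite{Ca}. See \cite{Zh} for recent work on higher-rank lattices in this setting.

\subsection{Measure equivalence rigidity}

The following notion is due to Gromov \cite{Gr}.

\begin{defintro}[Measure equivalence]
A \emph{coupling} of two countable groups is a nonzero standard $\sigma$-finite measure space on which they act freely by commuting measure-preserving transformations, each with a Borel fundamental domain of finite measure. The groups are \emph{measure equivalent} if they admit a coupling.
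\end{defintro}

This relation can be very coarse: it does not distinguish any two infinite amenable groups \cite{OW}. At the other extreme, Furman proved that a group measure equivalent to a lattice in a simple Lie group of higher rank is virtually a lattice in the same Lie group \cite{Fu1}. A group is \emph{superrigid} if every group measure equivalent to it is isomorphic to it up to finite kernels and finite index. Superrigidity was proved by Kida for non-exceptional mapping class groups \cite{Ki1} and for some amalgams \cite{Ki2}, by Guirardel and Horbez for $\mathrm{Out}(F_N)$ with $N\ge3$ \cite{GH}, and by Horbez and Huang for a class of Artin groups \cite{HH}.

Of the three families compared above, this leaves the Cremona group. We know of no earlier result on its measure equivalence class. Our main theorem describes this class completely.

\begin{theointro}[Theorem~\ref{theo:superrigid}]\label{intro:superrigid}
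Let $\Lambda$ be a countable group measure equivalent to $\Cr(k)$. Then $\Lambda$ has a finite normal subgroup $F$ such that $\Lambda/F$ is isomorphic either to $\Cr(k)$, or to $\Cr(k)\rtimes\langle\tau\rangle$ for an automorphism $\tau$ of $k$ of order $2$.
\end{theointro}

The second case only occurs in characteristic zero. We derive Theorem~\ref{intro:superrigid} from a description of couplings, which is a measurable counterpart of D\'eserti's theorem. Let $\Iso(K,K')$ be the space of field isomorphisms $K\to K'$, with the topology of pointwise convergence. The group $\Cr(k)\times\Cr(k')$ acts on it by $(g,g')\alpha=g'\alpha g^{-1}$.

\begin{theointro}[Theorem~\ref{theo:couplings}]\label{intro:couplings}
Every coupling of $\Cr(k)$ and $\Cr(k')$ admits an almost everywhere equivariant Borel map to $\Iso(K,K')$. In particular, $\Cr(k)$ and $\Cr(k')$ are measure equivalent if and only if $k$ and $k'$ are isomorphic.
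\end{theointro}

For instance, the groups $\Cr(\overline{\bF}_p)$ are pairwise not measure equivalent. Their subgroups $\PGL_3(\overline{\bF}_p)$ are locally finite, and so are all measure equivalent to $\bZ$.

\paragraph*{Proof ingredients.}
As in Kida's work \cite{Ki1}, we show that a coupling induces isomorphisms between two graphs, and then appeal to a combinatorial rigidity statement. We use the \emph{pencil graph}. Its vertices are the pencils of rational curves, and two pencils are adjacent when they form a birational system of coordinates. Up to subdivision, it is a subgraph of Wright's complex \cite{Wr}. Adjacency is detected by the criterion that Horbez and Huang use for curve graphs and their analogues \cite[Section~6]{HH}: two vertices are adjacent exactly when their common stabilizer virtually fixes no other vertex.

The main difficulty is to recognize the vertices. The stabilizer of a curve in a mapping class group is detected through its normal subgroup of Dehn twists. The stabilizer of a pencil is the Jonqui\`eres group $\PGL_2(k(x))\rtimes\PGL_2(k)$, which has no nontrivial amenable normal subgroup. We use two different arguments. When $k$ is not algebraic over a finite field, property~(T) first identifies the conjugates of $\PGL_3(k)$, and this gives control on all groups of bounded degree. When $k=\overline{\bF}_p$, the groups of bounded degree are amenable, and we use instead the arithmetic lattices contained in $\PGL_2(k(x))$. Both arguments rest on the following theorem.

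\begin{theointro}[Theorem~\ref{theo:boundary}]\label{intro:boundary}
Let $\partial_0\bH$ be the boundary of $\bH$, minus the countably many isotropic rays carried by Hirzebruch surfaces. The action of $\Cr(k)$ on $\partial_0\bH$ is Borel amenable.
\end{theointro}

\subsection{Orbit equivalence rigidity}

Two free ergodic probability measure-preserving actions are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to subsets of positive measure. The ratio of the measures of these subsets is the \emph{compression constant}.

\begin{theointro}[Theorem~\ref{theo:oe}]\label{intro:oe}
Let $\Cr(k)\actson X$ and $\Lambda\actson Y$ be free ergodic probability measure-preserving actions, with $\Lambda$ countable. If they are stably orbit equivalent, then they are virtually conjugate. If moreover $\Lambda=\Cr(k')$, then they are conjugate and the compression constant is $1$.
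\end{theointro}

\subsection{Organization of the paper}

Section~\ref{sec:background} recalls the Picard--Manin space and attaches canonical surfaces to its points. Section~\ref{sec:boundary} proves Theorem~\ref{intro:boundary}, and Section~\ref{sec:graph} studies the pencil graph. Section~\ref{sec:embeddings} contains the measure-theoretic tools, which are used in Section~\ref{sec:jonquieres} to recognize the Jonqui\`eres groups. The rigidity theorems are proved in Section~\ref{sec:rigidity}.

\section{Background on the Cremona group}\label{sec:background}

\emph{We set up the action of $G=\Cr(k)$ on the Picard--Manin space. We then associate minimal surfaces to its vectors, and use them to describe stabilizers.}

\subsection{The Picard--Manin space}

We refer to \cite{Ba} for surfaces in arbitrary characteristic, and to \cite{Ca,BC} for the Picard--Manin space.

A \emph{model} is a smooth projective $k$-surface $S$ with an identification $k(S)=K$, up to isomorphism. The group $G$ permutes the countably many models, and the stabilizer of $S$ is $\Aut(S)$. We say that $S$ \emph{dominates} $T$ if the induced birational map $S\dashrightarrow T$ is a morphism. It is then a composition of contractions of $(-1)$-curves. Any two models are dominated by a third. A model that is not isomorphic to $\bP^2$ dominates a Hirzebruch surface $\Hir_n$, with $n\ge0$.

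Let $Z$ be the direct limit of the N\'eron--Severi groups $\NS(S)$ under pull-back, with its intersection form. The group $G$ acts on $Z$ by isometries. For every model $S$ there is an orthogonal decomposition
$$Z=\NS(S)\oplus\bigoplus_{p\in\cB(S)}\bZ e_p,\qquad e_p^2=-1,$$
where $\cB(S)$ is the set of proper or infinitely near points of $S$, and $e_p$ is the exceptional class of $p$. Let $e_0$ be the class of a line in the standard model $\bP^2$, and let $\cB=\cB(\bP^2)$. Then $e_0\cdot ge_0$ is the degree of $g$. Resolving the indeterminacies of $g$ gives the following.
\begin{quote}
$(\ast)$ For every $g\in G$, there are finite sets $B_g,B'_g\subseteq\cB$ such that $g$ maps $\{e_p:p\in\cB\setminus B_g\}$ bijectively onto $\{e_q:q\in\cB\setminus B'_g\}$.
\end{quote}

The action extends to the space of real vectors $v=v_0e_0+\sum_{p\in\cB}v_pe_p$ with square-summable coordinates, and preserves the cone
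$$\cC=\{v: v^2\ge0,\ v\cdot e_0>0\}.$$
Two vectors of $\cC$ have positive product, unless they are isotropic and proportional. The set $\bH=\{v\in\cC:v^2=1\}$, with $\cosh d(v,w)=v\cdot w$, is a complete separable $\mathrm{CAT}(-1)$ space. Its boundary $\partial\bH$ is the set of isotropic rays in $\cC$. Normalizing $v_0=1$ identifies $\overline{\bH}=\bH\sqcup\partial\bH$ with the closed unit ball of $\ell^2(\cB)$. With the weak topology, this is a compact metrizable space on which $G$ acts by homeomorphisms. Its Borel sets are those of the norm topology.

We will constantly use the countable $G$-set
$$\Omega=\{u\in Z\cap\cC:u^2>0\}.$$
A subgroup of $G$ with a finite orbit in $\Omega$ has bounded orbits in $\bH$, so its elements have bounded degree.

\subsection{Planes and pencils}

A \emph{plane class} is an element of the orbit $Ge_0$. Plane classes are in bijection with the models isomorphic to $\bP^2$, and their stabilizers are the conjugates of $\PGL_3(k)$. By the Noether--Castelnuovo theorem, $G$ is generated by $\PGL_3(k)$ and the quadratic involution $(1/x,1/y)$. This involution lies in $\PGL_2(k)\times\PGL_2(k)$, which is generated by conjugates of translations. Thus $G$ is generated by the conjugates of $\PGL_3(k)$.

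A \emph{pencil} is a subfield $k(t)\subseteq K$ such that $K=k(t,s)$ for some $s$. On a suitable model, $t$ is a morphism to $\bP^1$ whose generic fiber is a projective line. We identify the pencil with the class $\pi\in Z$ of a fiber, which determines it. This class is primitive and isotropic, so the set $\cP$ of pencils may also be viewed as a subset of $\partial\bH$. On any model $S$ we have
$$\pi=C-\sum_{p\in\cB(S)}m_pe_p,$$
where $C\in\NS(S)$ is the class of a general member and the $m_p\ge0$ are the multiplicities of the base points. If $E_1,E_2$ are $(-1)$-curves on a model and $E_1\cdot E_2=1$, then $E_1+E_2\in\cP$. Indeed, contracting $E_1$ turns $E_2$ into a smooth rational curve of square zero on a rational surface.

The group $G$ is transitive on $\cP$. The stabilizer of $\pi_0=k(x)$ is the \emph{Jonqui\`eres group}
$$J=\PGL_2(k(x))\rtimes\PGL_2(k).$$
We write $J_\pi$ for the stabilizer of $\pi$. Note that the sum of two distinct pencils belongs to $\Omega$.

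\begin{lemma}\label{lemma:J-orbits}
The subgroup $D=\{(x,r(x)y):r\in k(x)^*\}$ of $J$ has no finite orbit in $\Omega$. For $\pi\in\cP$, the only finite $J_\pi$-orbit in $\cP$ is $\{\pi\}$.
\end{lemma}

\begin{proof}
The map $(x,x^ny)$ has degree $n+1$, which gives the first assertion. If $\pi_1\neq\pi$ had a finite $J_\pi$-orbit, so would $\pi+\pi_1\in\Omega$. This is impossible, since $J_\pi$ contains a conjugate of $D$.
\end{proof}

\subsection{Canonical models}

Let $v\in\cC$ and $\delta\ge0$. A model $S$ is \emph{$(v,\delta)$-adapted} if $|v\cdot e_p|\le\delta$ for all $p\in\cB(S)$. The next proof follows the classical argument for the uniqueness of minimal models of non-ruled surfaces.

\begin{lemma}\label{lemma:model}
Assume that a $(v,\delta)$-adapted model exists, and that $v\cdot w>2\delta$ for all $w\in\Omega\cup\cP$. Then there is an adapted model $S(v,\delta)$ that is dominated by all adapted models.
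\end{lemma}

\begin{proof}
Call a $(-1)$-curve $E$ on an adapted model \emph{admissible} if $|v\cdot E|\le\delta$. This is exactly the condition for the contracted surface to be adapted. A model dominating an adapted model is adapted, so every morphism between adapted models is a composition of admissible contractions.

Two distinct admissible curves $E_1,E_2$ are disjoint. Otherwise $E_1+E_2$ would belong to $\cP$ (if $E_1\cdot E_2=1$) or to $\Omega$ (if $E_1\cdot E_2\ge2$), whereas $v\cdot(E_1+E_2)\le2\delta$. So each of them remains admissible after contracting the other, and the two contractions commute. By induction on the Picard rank, all maximal sequences of admissible contractions starting from a given adapted model end at the same model. Any two adapted models are dominated by a third, so this final model does not depend on the starting point.
\end{proof}

The lemma applies with $\delta=0$ whenever $v\in\cC\cap(Z\otimes\bR)$ is not proportional to a pencil. It then provides a smallest model $S(v)$ such that $v\in\NS(S(v))\otimes\bR$.

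\begin{cor}\label{cor:u}
There is a $G$-equivariant Borel map $\bu:\bH\to\Omega$.
\end{cor}

\begin{proof}
For $z\in\bH$, let $c(z)=\inf\{z\cdot w:w\in Z\cap\cC\}$. It is positive, because $z\cdot w\ge e^{-d(z,e_0)}\,e_0\cdot w$ for all $w\in\cC$. The coordinates of $z$ tend to zero, so a $(z,c(z)/3)$-adapted model exists. Let $S=S(z,c(z)/3)$. The orthogonal projection of $z$ to $\NS(S)\otimes\bR$ has positive square. Hence the elements of $\Omega\cap\NS(S)$ that minimize the product with $z$ form a nonempty finite set. Let $\bu(z)$ be their sum. This construction is equivariant, and is described by countably many Borel conditions on $z$.
\end{proof}

\begin{cor}\label{cor:regularize}
Let $A\subseteq G$ be a subgroup that fixes some $u\in\Omega$ and preserves a finitely generated subgroup $L\subseteq Z$. Then $A$ acts by automorphisms on a model $S$ with $L+\bZ u\subseteq\NS(S)$, and its image in $\mathrm{GL}(\NS(S))$ is finite.
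\end{cor}

\begin{proof}
We may assume that $u\in L$. Choose $z\in L\otimes\bR$ close to $u$, whose coordinates in a basis of $L$ are linearly independent over $\mathbb{Q}$. Then $z\in\NS(S)\otimes\bR$ if and only if $L\subseteq\NS(S)$. So $S=S(z)$ is the smallest model whose N\'eron--Severi group contains $L$, and it is $A$-invariant. The image of $A$ is finite because the orthogonal complement of $u$ in $\NS(S)$ is negative definite.
\end{proof}

Let $R_n\subseteq J$ be the group of automorphisms of $\Hir_n$ that act trivially on $\NS(\Hir_n)$. Thus $R_0=\PGL_2(k)\times\PGL_2(k)$, and for $n\ge1$ the group $R_n=\Aut(\Hir_n)$ consists of the maps
\begin{equation}\label{eq:Rn}
\left(\frac{ax+b}{cx+d},\ \frac{\lambda y+Q(x)}{(cx+d)^n}\right),\qquad ad-bc\neq0,\quad\lambda\in k^*,\quad\deg Q\le n.
\end{equation}
Let $\cD$ be the countable $G$-set of pairs $(L,u)$, where $u\in\Omega$ and $L\subseteq Z$ is a finitely generated subgroup of rank at least $3$.

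\begin{cor}\label{cor:stabilizers}
\begin{enumerate}
\item If $u\in\Omega$ is not a multiple of a plane class, then a finite-index subgroup of $\Stab_G(u)$ is conjugate into some $R_n$.
\item The stabilizer of every element of $\cD$ is virtually solvable.
\end{enumerate}
\end{cor}

\begin{proof}
In both cases, Corollary~\ref{cor:regularize} gives a finite-index subgroup $A$ acting on a model $S\not\cong\bP^2$, trivially on $\NS(S)$. Such a group preserves every $(-1)$-curve. It therefore descends along a sequence of contractions $S\to\Hir_n$, which proves the first assertion.

In the second case $S$ has Picard rank at least $3$, so $A$ fixes a point of $\Hir_n$. The stabilizer of a point in $R_n$ is solvable. This is clear for $n=0$. For $n\ge1$, the stabilizer fixes a point of the base $\bP^1$, and the kernel of $R_n\to\PGL_2(k)$ is solvable.
\end{proof}

\section{Amenability of the boundary action}\label{sec:boundary}

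\emph{We attach to a boundary point a sequence of probability measures on $\cD$. There are two constructions, depending on whether the point has finitely or infinitely many nonzero coordinates.}
\medskip

Let $\partial_0\bH$ be the set of points of $\partial\bH$ that do not lie in $\NS(S)\otimes\bR$ for any model $S$ of Picard rank $2$. Its complement is countable and contains $\cP$. Write
$$\partial\bH=\partial_0\bH\sqcup\partial_1\bH\sqcup\cP.$$
A sequence of Borel maps $\mu_n$ from a $G$-space to $\Prob(\cD)$ is \emph{asymptotically equivariant} if $\|\mu_n(g\xi)-g\mu_n(\xi)\|_1\to0$ for all $g$ and $\xi$.

\begin{theo}\label{theo:boundary}
There is an asymptotically equivariant sequence of Borel maps $\mu_n:\partial_0\bH\to\Prob(\cD)$. There is also a $G$-equivariant map $\partial_1\bH\to\Omega$.
\end{theo}

Since stabilizers in $\cD$ are amenable, a criterion of Ozawa (\cite{Oz}, see \cite[Proposition~2.12]{BGH}) turns $(\mu_n)$ into an asymptotically equivariant sequence with values in $\Prob(G)$. This is the Borel amenability stated in Theorem~\ref{intro:boundary}. In what follows we only use the maps $\mu_n$ themselves.

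\begin{proof}
Let $\xi\in\partial_1\bH$. Both isotropic rays of $\Hir_0$ are pencils, so $S(\xi)\cong\Hir_n$ with $n\ge1$. The stabilizer of $\xi$ acts on $S(\xi)$, trivially on its N\'eron--Severi group, and so fixes an element of $\Omega$. Making one choice in each orbit gives the second assertion.

Now let $\xi\in\partial_0\bH$ be spanned by $v=e_0+\sum v_pe_p$. The two cases below form a $G$-invariant Borel partition.

\medskip\noindent
\emph{Case 1: infinitely many $v_p$ are nonzero.} For $t\in\bR$, let
$$v^t=v-\sum_{|v_p|<e^{-t}}v_pe_p.$$
As $v$ is isotropic, $v^t$ has positive square. Let $z_t\in\bH$ be its normalization. Let $L_t$ be the span of the classes $e_p$ such that $|v_p|$ is one of the three largest elements of the set $\{|v_q|:|v_q|<e^{-t}\}$. These three numbers are nonzero, so $L_t$ has finite rank, at least $3$. Set $\kappa_t(\xi)=(L_t,\bu(z_t))\in\cD$, and
$$\mu_n(\xi)=\frac1n\int_0^n\delta_{\kappa_t(\xi)}\,dt.$$
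These maps are Borel. Fix $g\in G$. For $t$ large, $e^{-t}$ is smaller than all nonzero numbers among the $|v_p|$ with $p\in B_g$ and the $|(gv)_q|$ with $q\in B'_g$. By $(\ast)$, the map $g$ then sends
$$\{e_p:0<|v_p|<e^{-t}\}\quad\text{onto}\quad\{e_q:0<|(gv)_q|<e^{-t}\},$$
and respects the coefficients. The normalized vector spanning $g\xi$ is $gv/\lambda$, with $\lambda=gv\cdot e_0$. Therefore
$$g\kappa_t(\xi)=\kappa_{t+\log\lambda}(g\xi)\quad\text{for all large }t,$$
and $\|g\mu_n(\xi)-\mu_n(g\xi)\|_1=O(1/n)$.

\medskip\noindent
\emph{Case 2: $v\in Z\otimes\bR$.} The model $S=S(v)$ has Picard rank $r\ge3$, and $\xi$ is a boundary point of the finite-dimensional hyperbolic space $\bH_S=\bH\cap(\NS(S)\otimes\bR)$. Given $o\in\bH_S$, identify $\bH_S$ with the upper half-space $\bR^{r-2}\times\bR_{>0}$ so that $\xi=\infty$ and $o=(0,1)$. Let $m_n(o,\xi)$ be the law of $(b,e^t)$, where $t$ is uniform in $[0,n]$ and, given $t$, the point $b$ is uniform in the Euclidean ball of radius $e^t$ about $0$. The identification is unique up to an orthogonal transformation, so this law is well defined.

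Changing $o$ amounts to applying a Euclidean similarity. This shifts $t$ by a constant, and translates the balls by a fixed vector. Hence $m_n(o,\xi)-m_n(o',\xi)$ tends to zero in total variation, for all $o,o'$.

Choose a point $o_S\in\bH_S$ for each model $S$, and let $\mu_n(\xi)$ be the image of $m_n(o_S,\xi)$ under $z\mapsto(\NS(S),\bu(z))$. These maps are Borel. They are asymptotically equivariant, because $g\,m_n(o_S,\xi)=m_n(go_S,g\xi)$ and the points $go_S$ and $o_{gS}$ both lie in $\bH_{gS}$.
\end{proof}

\section{The pencil graph}\label{sec:graph}

\emph{We show that adjacency of pencils can be read from stabilizers, and that isomorphisms of pencil graphs come from isomorphisms of fields.}

\begin{de}[Pencil graph]
The graph $\Theta(k)$ has vertex set $\cP$, and two pencils $\pi_1,\pi_2$ are adjacent when $\pi_1\cdot\pi_2=1$. Equivalently, they are the two rulings of a model isomorphic to $\bP^1\times\bP^1$.
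\end{de}

\subsection{Characterizing adjacency}

The proof of the next lemma is the classical Noether--Fano argument.

\begin{lemma}\label{lemma:third}
Let $S$ be a model and let $\pi_1,\pi_2\in\NS(S)$ be pencils with $d=\pi_1\cdot\pi_2\ge2$. Then $\NS(S)$ contains a pencil adjacent to $\pi_1$.
\end{lemma}

\begin{proof}
By contracting curves in the fibers of $\pi_1$, we see that $S$ dominates a model $T\cong\Hir_n$ ruled by $\pi_1$. Write $\pi_2=C-\sum m_pe_p$ with $C\in\NS(T)$, and choose $T$ so that $C^2$ is minimal. Since $\pi_2\in\NS(S)$, all base points are blown up in $S$.

The elementary transformation of $T$ at a proper base point $p$ is again dominated by $S$. It changes $C^2$ by $(d-m_p)^2-m_p^2$, so $m_p\le d/2$. Multiplicities do not increase at infinitely near points, and thus $M=\max m_p\le d/2$.

Let $E$ be a section of $T$ with $E^2=-n$. Put $e=C\cdot E\ge0$ and $s=nd+2e$. Then $C^2=ds$ and $-K_T\cdot C=s+2d$. The relations $\pi_2^2=0$ and $K_S\cdot\pi_2=-2$ read $\sum m_p^2=ds$ and $\sum m_p=s+2d-2$. Hence
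\begin{equation}\label{eq:noether}
ds\le M(s+2d-2).
\end{equation}
With $M\le d/2$ this gives $s\le2d-2$, so $n\le1$. If $n=0$, the second ruling of $T$ is the desired pencil.

If $n=1$, then $2e\le d-2$. Suppose that all proper base points lie on $E$. Then $M\le e$, and \eqref{eq:noether} becomes $(d-2e)(d+e)+2e\le0$, which is false. So there is a base point $q\in T\setminus E$. In the plane obtained by contracting $E$, the lines through $q$ form the pencil $E+\pi_1-e_q\in\NS(S)$, and it is adjacent to $\pi_1$.
\end{proof}

\begin{prop}\label{prop:adjacency}
Two distinct pencils $\pi_1,\pi_2$ are adjacent if and only if $J_{\pi_1}\cap J_{\pi_2}$ has no finite orbit in $\cP\setminus\{\pi_1,\pi_2\}$.
\end{prop}

\begin{proof}
If they are adjacent, the intersection is $\PGL_2(k)\times\PGL_2(k)$, which is transitive on the points of $\bP^1\times\bP^1$. Any other pencil has a nonempty finite set of base points on this surface, so its orbit is infinite.

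If they are not adjacent, apply Corollary~\ref{cor:regularize} with $L=\bZ\pi_1+\bZ\pi_2$ and $u=\pi_1+\pi_2$. All classes on the resulting model have finite orbits, and Lemma~\ref{lemma:third} provides a third pencil among them.
\end{proof}

\subsection{Combinatorial rigidity}

The following statement plays the role of Ivanov's theorem on the curve graph \cite{Iv}.

\begin{prop}\label{prop:ivanov}
Every graph isomorphism $\Theta(k)\to\Theta(k')$ is induced by a unique element of $\Iso(K,K')$.
\end{prop}

\begin{proof}
For a plane class $h$, the pencils of lines $h-e_z$ through the points $z$ of the corresponding plane form an infinite clique $\Pi(h)$. We identify $\Pi(h)$ with the set of points of this plane.

\medskip\noindent
\emph{Step 1: the graph determines the planes and their lines.} Let $\pi_1,\pi_2$ be the rulings of a model $T\cong\bP^1\times\bP^1$. A pencil adjacent to both has bidegree $(1,1)$ and square zero, so it has the form
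$$\pi_{pq}=\pi_1+\pi_2-e_p-e_q.$$
The pairs $\{p,q\}$ that occur are those where $p$ is a proper point of $T$, and $q$ is a point of the blow-up of $T$ at $p$ lying outside the strict transforms of the two fibers through $p$. Contracting these two curves gives the plane of class $h_p=\pi_1+\pi_2-e_p$, and
$$\Pi(h_p)=\{\pi_1,\pi_2\}\cup\{\pi_{pq}:q\text{ as above}\}.$$
In this plane, the line through the points $\pi_1$ and $\pi_2$ is the exceptional curve of $p$. Conversely, every plane whose clique contains $\pi_1,\pi_2$ is some $h_p$: blow up these two points and contract the line joining them.

We have $\pi_{pq}\cdot\pi_{p'q'}=2-|\{p,q\}\cap\{p',q'\}|$. An infinite family of pairwise intersecting pairs has a common element. This element is a proper point, since an infinitely near point belongs to only one of our pairs. It follows that the infinite maximal cliques of $\Theta(k)$ are exactly the sets $\Pi(h)$, and that $\Pi(h)$ determines $h$.

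The triangle $\{\pi_1,\pi_2,\pi_{pq}\}$ lies only in $\Pi(h_p)$ if $q$ is infinitely near to $p$. Otherwise it lies exactly in $\Pi(h_p)$ and $\Pi(h_q)$. Thus three distinct points $z_1,z_2,z_3$ of $\Pi(h)$ are collinear if and only if they lie in no other infinite maximal clique. If they are not collinear, the only other such clique is $\Pi(h^*)$, where $h^*=2h-e_{z_1}-e_{z_2}-e_{z_3}$ is obtained by the quadratic transformation based at these points.

\medskip\noindent
\emph{Step 2: normalizing on one plane.} By Step~1, an isomorphism $\alpha:\Theta(k)\to\Theta(k')$ restricts to a collineation from $\Pi(e_0)$ to a plane over $k'$. By the fundamental theorem of projective geometry, this collineation is semilinear. So $\alpha$ agrees on $\Pi(e_0)$ with an element of $\Iso(K,K')$. This element is unique: an automorphism of $K$ that fixes $\Pi(e_0)$ pointwise is a semilinear automorphism of $\bP^2$ fixing every point. It remains to show that an automorphism $\alpha$ of $\Theta(k)$ that fixes $\Pi(e_0)$ pointwise is the identity.

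\medskip\noindent
\emph{Step 3: propagation.} Suppose that $\alpha$ fixes $\Pi(h)$ pointwise, and let $h^*$ be as above. Then $\alpha$ preserves $\Pi(h^*)$. Let $z$ be a point of the plane $h$ outside the three lines $z_iz_j$. It is also a point of the plane $h^*$. For any vertex $h^*-e_w$ of $\Pi(h^*)\setminus\Pi(h)$, the product $(h^*-e_w)\cdot(h-e_z)$ equals $1$ if $w=z$, and $2$ otherwise. So $\alpha$ fixes $h^*-e_z$.

The collineation induced by $\alpha$ on $\Pi(h^*)$ thus fixes the complement of three lines pointwise, and is the identity. By the Noether--Castelnuovo theorem, $\alpha$ fixes every $\Pi(h)$ pointwise. These cliques cover $\cP$.
\end{proof}

\section{Measure embeddings and invariant sections}\label{sec:embeddings}

\emph{A coupling lets each subgroup of one group act on fields of objects attached to the other. We set up this language, and then examine the fixed points of such actions in the hyperbolic space and in its boundary. Null sets are ignored throughout.}

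\subsection{General facts}

\begin{de}[Measure embeddings, sections]
Let $H$ and $A$ be countable groups. A \emph{measure embedding} of $H$ in $A$ is a nonzero standard $\sigma$-finite measure space $(\Sigma,m)$ with commuting free measure-preserving actions of $H$ and $A$ that both have Borel fundamental domains, the one for $A$ being of finite measure.

Let $Y$ be a standard Borel $A$-space. A \emph{partial $H$-section} to $Y$ is an $H$-invariant and $A$-equivariant Borel map $\Sigma_0\to Y$, where $\Sigma_0\subseteq\Sigma$ is an $(H\times A)$-invariant set of positive measure. It is a \emph{section} if $\Sigma_0=\Sigma$.
\end{de}

The quotient $\Sigma/A$ carries a finite $H$-invariant measure. Partial sections to $Y$ can be patched together, so if one exists, there is one with a largest domain.

Suppose that $Y$ is countable, and that a partial section $f$ takes the value $y$ with positive measure. Distinct $\Stab_A(y)$-orbits in $f^{-1}(y)$ lie in distinct $A$-orbits. Therefore
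\begin{equation}\label{eq:fiber}
f^{-1}(y)\text{ is a measure embedding of }H\text{ in }\Stab_A(y).
\end{equation}

In the next three lemmas, $\Sigma$ is a measure embedding of $H$ in $A$, and $X$ is a fundamental domain for $A$.

\begin{lemma}\label{lemma:finite-orbit}
Let $\psi$ be an $A$-invariant and $H$-equivariant Borel map from $\Sigma$ to a countable $H$-set. Then $\psi(\omega)$ has a finite $H$-orbit for almost every $\omega$.
\end{lemma}

\begin{proof}
The image under $\psi$ of the measure on $\Sigma/A$ is finite and $H$-invariant.
\end{proof}

\begin{lemma}\label{lemma:amenable}
Let $\mathcal{E}$ be a countable $A$-set with amenable stabilizers. Let $Y$ be a standard Borel $A$-space with an asymptotically equivariant sequence of Borel maps $\mu_n:Y\to\Prob(\mathcal{E})$. If $H$ has a partial section to $Y$, then $H$ is amenable.
\end{lemma}

\begin{proof}
We may assume that we have a section $f$. Translating Reiter sequences of stabilizers gives an asymptotically equivariant sequence $\sigma_j:\mathcal{E}\to\Prob(A)$. Let $\nu_{n,j}(y)=\sum_{e\in\mathcal E}\mu_n(y)(e)\,\sigma_j(e)$. For all $a\in A$ and $y\in Y$,
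$$\limsup_j\|\nu_{n,j}(ay)-a\nu_{n,j}(y)\|_1\le\|\mu_n(ay)-a\mu_n(y)\|_1.$$
For $a\in A$ and $\omega\in X$, let $F_{n,j}(a\omega)=\nu_{n,j}(f(\omega))(a^{-1})$. This is a nonnegative function on $\Sigma$ with integral $m(X)$. Given $h\in H$ and $\omega\in X$, write $h\omega=c\omega_1$ with $c\in A$ and $\omega_1\in X$. Then $f(\omega)=cf(\omega_1)$, and
$$\int_\Sigma|F_{n,j}\circ h-F_{n,j}|\,dm=\int_X\|c\nu_{n,j}(f(\omega_1))-\nu_{n,j}(cf(\omega_1))\|_1\,dm(\omega).$$
The integrand is at most $2$, so this tends to zero on taking $\limsup_j$ and then $\lim_n$. Integrating $F_{n,j}$ over the translates of a fundamental domain for $H$ gives almost invariant vectors in $\ell^1(H)$.
\end{proof}

Recall that a countable group has the \emph{Haagerup property} if it has a unitary representation with almost invariant vectors whose matrix coefficients vanish at infinity. The next lemma is a form of the known rigidity of cocycles from Kazhdan groups to such groups, see \cite{Jo}.

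\begin{lemma}\label{lemma:haagerup}
Assume that $H$ has property~(T), and that $A$ has a finite subnormal series whose quotients have the Haagerup property. Then $H$ is finite.
\end{lemma}

\begin{proof}
If $A$ is trivial, then $\Sigma$ has finite measure and $H$ is finite. By induction, it suffices to show that if $A/N$ has the Haagerup property, then $H$ has a measure embedding in $N$.

Let $\cH$ be a separable representation of $A/N$ as in the definition, with almost invariant unit vectors $\eta_j$. The group $H$ acts unitarily on the space of $A$-equivariant maps $\Sigma\to\cH$ that are square-integrable on $X$. By dominated convergence, the maps equal to $\eta_j$ on $X$ are almost invariant. So there is a nonzero $H$-invariant map $\eta$.

Let $\eta_0\ne0$ be in its essential range, and let $B$ be the open ball of radius $\|\eta_0\|/2$ about $\eta_0$. The set $\eta^{-1}(B)$ has positive measure and is $(H\times N)$-invariant. Only finitely many $a\in A/N$ satisfy $aB\cap B\neq\emptyset$. So each $A$-orbit meets $\eta^{-1}(B)$ in a bounded number of $N$-orbits, and $N$ has a fundamental domain of finite measure in $\eta^{-1}(B)$.
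\end{proof}

\subsection{Bounded subgroups}

Let $G'=\Cr(k')$, and mark with a prime the objects attached to $G'$. For the rest of this section, $\Sigma$ is a measure embedding of a countable group $\Gamma$ in $G'$.

\begin{de}
A subgroup $H\subseteq\Gamma$ is \emph{$\Sigma$-bounded} if it has a section to $\Omega'$. It is \emph{nowhere $\Sigma$-bounded} if it has no partial section to $\Omega'$.
\end{de}

By Corollary~\ref{cor:u}, one may replace $\Omega'$ by $\bH'$ here. Subgroups and conjugates of $\Sigma$-bounded groups are $\Sigma$-bounded.

For $t>0$, the kernel $(z\cdot w)^{-t}$ on $\bH'$ is positive definite. Indeed, in the unit ball it reads
$$(1-|a|^2)^{t/2}(1-|b|^2)^{t/2}(1-\langle a,b\rangle)^{-t},$$
and $(1-s)^{-t}$ has nonnegative Taylor coefficients. We obtain a unitary representation $\cH_t$ of $G'$ and an equivariant map $\iota_t:\bH'\to\cH_t$ whose image has dense span, with $\langle\iota_tz,\iota_tw\rangle=(z\cdot w)^{-t}$.

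\begin{lemma}\label{lemma:center}
There are $G'$-equivariant Borel maps $\cH_t\setminus\{0\}\to\bH'$ and $\Prob(\bH')\to\bH'$.
\end{lemma}

\begin{proof}
For $\eta\neq0$, the continuous function $z\mapsto|\langle\eta,\iota_tz\rangle|$ is nonzero. It tends to zero as $d(e_0,z)\to\infty$, as one sees by approximating $\eta$ by finite linear combinations of vectors $\iota_tw$. The set where it exceeds half of its supremum is therefore nonempty, open and bounded. We send $\eta$ to the circumcenter of this set. This point is the limit of the circumcenters of the intersections of the set with the initial segments of a fixed dense sequence, so it is a Borel function of $\eta$ (compare \cite[Section~3.1]{HH}). For $\nu\in\Prob(\bH')$, apply this map to $\int\iota_1\,d\nu$, which has positive scalar product with $\iota_1e_0$.
\end{proof}

\begin{lemma}\label{lemma:bounded}
A subgroup $H\subseteq\Gamma$ is $\Sigma$-bounded in each of the following cases:
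\begin{enumerate}
\item $H$ has property~(T);
\item $H\subseteq FH_1\cdots H_r$, where $F\subseteq\Gamma$ is finite and the $H_i$ are $\Sigma$-bounded subgroups of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, after removing the largest domain of a partial section, we get an $(H\times G')$-invariant set $\Sigma_0$ of positive measure on which $H$ has no partial section to $\bH'$. Let $V_t$ be the unitary representation of $H$ on the $G'$-equivariant maps $\Sigma_0\to\cH_t$ that are square-integrable on $\Sigma_0/G'$. By Lemma~\ref{lemma:center}, no $V_t$ has a nonzero invariant vector.

Fix a $G'$-equivariant Borel map $f:\Sigma\to\bH'$. For $\gamma\in\Gamma$, let $\ell_\gamma(\omega)=d(f(\omega),f(\gamma^{-1}\omega))$, a function on $\Sigma/G'$. The vectors $\eta_t=\iota_t\circ f\in V_t$ all have the same norm, and
$$\langle h\eta_t,\eta_t\rangle=\int_{\Sigma_0/G'}(\cosh\ell_h)^{-t}\qquad(h\in H).$$
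As $t\to0$ they are almost invariant. In the first case, this contradicts property~(T) applied to $\bigoplus_nV_{1/n}$.

In the second case, let $f_i$ be an $H_i$-section to $\bH'$. For $h\in H_i$, the function $\ell_h$ is at most the sum of two functions having the law of $d(f,f_i)$. So $(\ell_h)_{h\in H_i}$ is bounded in probability. Since $\ell_{\gamma_1\gamma_2}\le\ell_{\gamma_1}+\ell_{\gamma_2}\circ\gamma_1^{-1}$, the same holds for $(\ell_h)_{h\in H}$. Hence $\inf_{h\in H}\langle h\eta_1,\eta_1\rangle>0$. The vector of least norm in the closed convex hull of $H\eta_1$ is then nonzero and invariant, a contradiction.
\end{proof}

\subsection{Nowhere bounded subgroups}

Let $\partial^{\le2}\bH'$ be the space of subsets of $\partial\bH'$ with one or two elements. The following argument goes back to Adams \cite{Ad}. We follow the form it takes for non-proper spaces in \cite{Ki1} and \cite[Section~6.3]{HH}.

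\begin{lemma}\label{lemma:adams}
Let $A\subseteq\Gamma$ be amenable and nowhere $\Sigma$-bounded. Then there is an $A$-section $\xi_A$ to $\partial^{\le2}\bH'$ that contains every other such section almost everywhere. It is invariant under every measure-preserving automorphism of $\Sigma$ that commutes with $G'$ and normalizes $A$.
\end{lemma}

\begin{proof}
As $A$ is amenable and $\overline{\bH'}$ is compact metrizable, there is an $A$-section to $\Prob(\overline{\bH'})$, see \cite[Section~4.3]{Zi}. Let $\nu$ be any such section. By Lemma~\ref{lemma:center}, almost every $\nu(\omega)$ gives zero mass to $\bH'$.

Three distinct isotropic rays, spanned by $v_1,v_2,v_3\in\cC'$, determine the ray of
$$(v_2\cdot v_3)v_1+(v_1\cdot v_3)v_2+(v_1\cdot v_2)v_3,$$
and hence a point of $\bH'$. Where $\nu(\omega)$ is not carried by two points, $\nu(\omega)^{\otimes3}$ charges the set of distinct triples and so produces a probability measure on $\bH'$. By Lemma~\ref{lemma:center} again, this only happens on a null set. So $\nu(\omega)$ is carried by at most two boundary points.

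Choose $\nu$ so that the integral over $\Sigma/G'$ of its number of atoms is maximal. The maximum is attained by a convex combination, with positive weights, of a maximizing sequence. Let $\xi_A$ be the set of atoms. Averaging $\nu$ with the uniform measure on another section to $\partial^{\le2}\bH'$ shows that $\xi_A$ contains that section. This property characterizes $\xi_A$, which gives the last assertion.
\end{proof}

\begin{prop}\label{prop:pencil}
Let $H\subseteq\Gamma$ be nonamenable and nowhere $\Sigma$-bounded. Then every $H$-section to $\partial^{\le2}\bH'$ is almost everywhere reduced to a single pencil. In particular, $H$ has at most one section to $\cP'$.
\end{prop}

\begin{proof}
Let $\xi$ be such a section. By averaging, the maps $\mu_n$ of Theorem~\ref{theo:boundary} extend to subsets of $\partial_0\bH'$ with one or two elements. Lemma~\ref{lemma:amenable} and Corollary~\ref{cor:stabilizers}(2) then show that $\xi$ avoids $\partial_0\bH'$ almost everywhere.

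Where $\xi$ meets $\partial_1\bH'$, we apply the equivariant map $\partial_1\bH'\to\Omega'$ to the points of the intersection and add up. Where $\xi$ consists of two pencils, we take their sum. On a set of positive measure, either operation would give a partial section to $\Omega'$. So both sets are null. For the last assertion, consider the union of two sections to $\cP'$.
\end{proof}

\section{Recognizing Jonqui\`eres groups}\label{sec:jonquieres}

\emph{We show that a coupling of two Cremona groups sends the stabilizer of a pencil to stabilizers of pencils. The proof depends on the nature of the fields.}

\begin{theo}\label{theo:jonquieres}
Let $\Sigma$ be a coupling of $G=\Cr(k)$ and $G'=\Cr(k')$. Then $J$ has a section to $\cP'$.
\end{theo}

We call a field \emph{locally finite} if it is algebraic over a finite field.

\subsection{Fields that are not locally finite}

The first half of the next lemma is a measurable version of Cantat's theorem on Kazhdan subgroups \cite{Ca}. Kida used property~(T) in a similar way to recognize the vertex groups of amalgams \cite{Ki2}. We rely on two results.
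\begin{itemize}
\item For every finitely generated ring $O$, the group $\mathrm{EL}_3(O)$ generated by the elementary matrices has property~(T) \cite{EJ}.
\item Every countable subgroup of $\mathrm{GL}_2$ over a field has the Haagerup property \cite{GHW}. The same follows for $\PGL_2$, which over an algebraically closed field is the quotient of $\SL_2$ by a finite subgroup.
\end{itemize}

\begin{lemma}\label{lemma:algebraic}
Assume that $k$ is not locally finite. Then $k'$ is not locally finite, and $\Stab_G(u)$ is $\Sigma$-bounded for every $u\in\Omega$.
\end{lemma}

\begin{proof}
Write $k$ as an increasing union of infinite finitely generated subrings $O_j$, and let $H_j$ be the image of $\mathrm{EL}_3(O_j)$ in $\PGL_3(k)$. These are infinite groups with property~(T), and their union is $\PSL_3(k)=\PGL_3(k)$. By Lemma~\ref{lemma:bounded}(1), each $H_j$ has a section to $\Omega'$.

Let $u'$ be a value taken with positive measure by such a section. By \eqref{eq:fiber} and Lemma~\ref{lemma:haagerup}, the group $\Stab_{G'}(u')$ has no finite subnormal series with Haagerup quotients. So it is not virtually a subgroup of $J'=\PGL_2(k'(x))\rtimes\PGL_2(k')$. By Corollary~\ref{cor:stabilizers}(1), $u'$ is a multiple of a plane class. Its stabilizer $\PGL_3(k')$ cannot be amenable, so $k'$ is not locally finite.

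Thus $H_j$ has a section to the set of plane classes. We claim that it is unique. If $h_1,h_2$ are two such sections, then $h_1+h_2$ is a section to $\Omega'$. So almost everywhere $h_1+h_2=rh$ for some plane class $h$. Intersecting with the canonical class of a model that dominates the three planes gives $r=2$. Taking squares gives $h_1\cdot h_2=1$, that is, $h_1=h_2$. The sections of the groups $H_j$ therefore all coincide with that of $H_1$, and $\PGL_3(k)$ is $\Sigma$-bounded.

Next, each $R_n$ is a product of finitely many subgroups that are conjugate in $G$ into $\PGL_3(k)$. Indeed $\PGL_2(k)=U^+U^-U^+U^-$, where $U^+$ is the group of translations and $U^-$ is its conjugate by $1/x$. This settles the case $n=0$. For $n\ge1$, the group $U^+$ lifts to $\{(x+t,y)\}\subseteq R_n$, and $U^-$ lifts to a conjugate of it. By \eqref{eq:Rn}, the kernel of $R_n\to\PGL_2(k)$ is the product of $\{(x,\lambda y)\}$ and the groups $\{(x,y+tx^i)\}$ for $0\le i\le n$. The map $(x,y/x^i)$ conjugates the latter to $\{(x,y+t)\}$.

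The lemma now follows from Corollary~\ref{cor:stabilizers}(1) and Lemma~\ref{lemma:bounded}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:jonquieres} when $k$ or $k'$ is not locally finite]
By Lemma~\ref{lemma:algebraic}, neither field is locally finite, and the lemma applies in both directions.

We claim that the abelian group $D$ of Lemma~\ref{lemma:J-orbits} is nowhere $\Sigma$-bounded. Otherwise, \eqref{eq:fiber} gives a subset $\Sigma_0\subseteq\Sigma$ that is a measure embedding of $D$ in $A'=\Stab_{G'}(u')$, for some $u'\in\Omega'$. Lemma~\ref{lemma:algebraic}, with $G$ and $G'$ exchanged, provides an $A'$-invariant and $G$-equivariant map $\Sigma\to\Omega$. By Lemma~\ref{lemma:finite-orbit} applied to $\Sigma_0$, the group $D$ has a finite orbit in $\Omega$. This contradicts Lemma~\ref{lemma:J-orbits}.

Let $\xi_D$ be given by Lemma~\ref{lemma:adams}. It is invariant under $N=D\rtimes\PGL_2(k)$, where $\PGL_2(k)$ acts on the coordinate $x$. The group $N$ is nowhere $\Sigma$-bounded, and it is nonamenable because $k$ is not locally finite. By Proposition~\ref{prop:pencil}, $\xi_D$ is a single pencil.

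The upper and lower triangular subgroups $B^\pm$ of $\PGL_2(k(x))$ are solvable and contain $D$. So the sections $\xi_{B^\pm}$ exist and are contained in $\xi_D$. As $\xi_D$ is a singleton, they are equal to it. Hence $\xi_D$ is invariant under $N$, $B^+$ and $B^-$, which generate $J$.
\end{proof}

\subsection{Locally finite fields}

\begin{proof}[Proof of Theorem~\ref{theo:jonquieres} when $k$ and $k'$ are locally finite]
By Corollary~\ref{cor:stabilizers}(1), all stabilizers in $\Omega'$ are now amenable. Lemma~\ref{lemma:amenable} then shows that a nonamenable group is nowhere bounded, for any measure embedding in $G'$. So Proposition~\ref{prop:pencil} applies to every nonamenable group.

Let $\bF\subseteq k$ be a finite subfield. The group $\Delta=\SL_2(\bF[x,x^{-1}])$ is a lattice in
$$\mathsf{L}=\mathsf{L}_1\times\mathsf{L}_2=\SL_2(\bF(\!(x)\!))\times\SL_2(\bF(\!(x^{-1})\!)),$$
see \cite[Section~I.3.2]{Ma}. It acts on $\Sigma$ through its image $\overline\Delta=\Delta/\{\pm1\}\subseteq J$. Consider the induced space
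$$\widehat\Sigma=(\mathsf{L}\times\Sigma)/\Delta,\qquad\delta\cdot(l,\omega)=(l\delta^{-1},\delta\omega).$$
It carries commuting measure-preserving actions of $\mathsf{L}$ and $G'$, and $G'$ has a fundamental domain of finite measure. As an $\mathsf{L}$-space, $\widehat\Sigma$ is the product of $\mathsf{L}/\{\pm1\}$ with a fundamental domain for $\overline\Delta$ in $\Sigma$. So $\widehat\Sigma$ is a measure embedding in $G'$ of every torsion-free discrete subgroup of $\mathsf{L}$. Fix discrete nonabelian free subgroups $F_i\subseteq\mathsf{L}_i$, and let $A\subseteq\mathsf{L}_1$ be generated by $a=\mathrm{diag}(x,x^{-1})$.

We claim that $A$ is nowhere $\widehat\Sigma$-bounded. The graph of a partial $A$-section to $\Omega'$ is an $a$-invariant subset of $(\widehat\Sigma\times\Omega')/G'$ of finite positive measure. Its indicator function is an $a$-invariant vector in a continuous unitary representation of $\mathsf{L}_1$. By Mautner's lemma \cite[Section~1.4]{BHV}, this vector is fixed by the upper and lower unipotent subgroups, hence by $\mathsf{L}_1$. We would thus get a partial $F_1$-section to $\Omega'$, which is impossible.

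The section $\xi_A$ of Lemma~\ref{lemma:adams} is invariant under $\mathsf{L}_2$, which commutes with $A$. By Proposition~\ref{prop:pencil}, it is the unique $F_2$-section to $\cP'$. Since $\mathsf{L}_1$ commutes with $F_2$, it is also invariant under $\mathsf{L}_1$. By Fubini's theorem, its lift to $\mathsf{L}\times\Sigma$ is almost everywhere independent of the first coordinate. It therefore defines a $\overline\Delta$-section $\varphi_\bF:\Sigma\to\cP'$.

We enlarge its invariance group by using uniqueness three times. First, every $g\in\PGL_2(\bF(x))$ commensurates $\overline\Delta$, because nonzero ideals of $\bF[x,x^{-1}]$ have finite index. So $\varphi_\bF\circ g$ and $\varphi_\bF$ are sections for the same nonamenable group, and they coincide. Second, $\varphi_\bF$ does not change when $\bF$ is enlarged. We obtain a single section $\varphi$, invariant under $\bigcup_\bF\PGL_2(\bF(x))=\PGL_2(k(x))$. Third, this group is normal in $J$, so $\varphi$ is $J$-invariant.
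\end{proof}

\section{Measure equivalence rigidity and applications}\label{sec:rigidity}

\emph{We first describe the couplings of two Cremona groups. We then treat an arbitrary measure equivalent group, where the field automorphisms require some care, and we end with orbit equivalence.}

\subsection{Couplings of Cremona groups}

\begin{theo}\label{theo:couplings}
Let $\Sigma$ be a coupling of $G=\Cr(k)$ and $G'=\Cr(k')$. There is an almost everywhere $(G\times G')$-equivariant Borel map $\Sigma\to\Iso(K,K')$. In particular $k\cong k'$.
\end{theo}

\begin{proof}
Let $\varphi$ be a $J$-section to $\cP'$, as given by Theorem~\ref{theo:jonquieres}. Define $\theta_\omega:\cP\to\cP'$ by $\theta_\omega(g\pi_0)=\varphi(g^{-1}\omega)$. Exchanging $G$ and $G'$ gives maps $\theta'_\omega:\cP'\to\cP$. They satisfy
$$\theta_{gg'\omega}=g'\theta_\omega g^{-1},\qquad\theta'_{gg'\omega}=g\,\theta'_\omega g'^{-1}.$$

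Suppose that $\Sigma_0=\{\omega:\theta_\omega(\pi)=\pi'\}$ has positive measure. By \eqref{eq:fiber}, it is a measure embedding of $J_\pi$ in $J'_{\pi'}$. The map $\omega\mapsto\theta'_\omega(\pi')$ is $J'_{\pi'}$-invariant and $G$-equivariant. By Lemma~\ref{lemma:finite-orbit}, its values on $\Sigma_0$ have finite $J_\pi$-orbits, so they equal $\pi$ by Lemma~\ref{lemma:J-orbits}. By countability and symmetry, $\theta_\omega$ and $\theta'_\omega$ are inverse bijections for almost every $\omega$.

Now let $\pi_1,\pi_2$ be adjacent, and let $\pi'_1,\pi'_2$ be distinct and not adjacent. Suppose that
$$\Sigma_1=\{\omega:\theta_\omega(\pi_1)=\pi'_1,\ \theta_\omega(\pi_2)=\pi'_2\}$$
has positive measure. It is a measure embedding of $H=J_{\pi_1}\cap J_{\pi_2}$ in $H'=J'_{\pi'_1}\cap J'_{\pi'_2}$. By Proposition~\ref{prop:adjacency}, $H'$ has a finite orbit $W\subseteq\cP'\setminus\{\pi'_1,\pi'_2\}$. The map $\omega\mapsto\theta'_\omega(W)$ is $H'$-invariant and $G$-equivariant, and on $\Sigma_1$ its values are nonempty finite subsets of $\cP\setminus\{\pi_1,\pi_2\}$. By Lemma~\ref{lemma:finite-orbit}, $H$ has a finite orbit in $\cP\setminus\{\pi_1,\pi_2\}$. This contradicts Proposition~\ref{prop:adjacency}.

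By countability and symmetry again, almost every $\theta_\omega$ is a graph isomorphism. By Proposition~\ref{prop:ivanov}, the natural continuous map from $\Iso(K,K')$ to the space of graph isomorphisms is an equivariant bijection. Both spaces are standard Borel, so its inverse is Borel.
\end{proof}

\subsection{Superrigidity}

We use Furman's representation theorem \cite{Fu1}, in the form given by Kida.

\begin{theo}[{\cite[Theorem~3.5]{Ki2}}]\label{theo:furman}
Let $G$ be a countable subgroup of a standard Borel group $\mathbb{G}$. Assume that every self-coupling of $G$ has an almost everywhere equivariant Borel map to $\mathbb{G}$, for the action of $G\times G$ by left and right multiplication. Assume also that the Dirac mass at the identity is the only probability measure on $\mathbb{G}$ invariant under conjugation by $G$.

Then for every coupling $\Sigma$ of $G$ with a countable group $\Lambda$, there are a homomorphism $\rho:\Lambda\to\mathbb{G}$ and a Borel map $\Phi:\Sigma\to\mathbb{G}$ such that, almost everywhere,
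\begin{equation}\label{eq:Phi}
\Phi(g\lambda\omega)=g\,\Phi(\omega)\,\rho(\lambda)^{-1}\qquad(g\in G,\ \lambda\in\Lambda).
\end{equation}
\end{theo}

\begin{lemma}\label{lemma:icc}
The Dirac mass at the identity is the only probability measure on $\Aut(K)$ invariant under conjugation by $G=\Cr(k)$.
\end{lemma}

\begin{proof}
Under such a measure, the law of $\alpha(\pi)$ is $J_\pi$-invariant for every $\pi\in\cP$. By Lemma~\ref{lemma:J-orbits}, $\alpha(\pi)=\pi$ almost surely. We conclude by Proposition~\ref{prop:ivanov}.
\end{proof}

For a compact subgroup $C\subseteq\Aut(k)$, the group $G\rtimes C$ is locally compact and unimodular, with $G$ discrete and $C$ open. It contains $G$ as a lattice. So superrigidity requires the following fact.

\begin{lemma}\label{lemma:lattice}
Let $C\subseteq\Aut(k)$ be a compact subgroup. Every lattice $\Gamma$ of $G\rtimes C$ contains $G$ with index at most $2$.
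\end{lemma}

\begin{proof}
Give $C$ mass $1$, and let $V$ be the covolume of $\Gamma$. Fix $g\in G$ and $\gamma\in\SL_3(k)$. We show that $\Gamma$ contains $g\bar\gamma g^{-1}$, where $\bar\gamma$ is the image of $\gamma$ in $\PGL_3(k)$. Such elements generate $G$.

Every sufficiently small open subgroup $C_0\subseteq C$ meets $\Gamma$ trivially and fixes the coefficients of $g$ and $\gamma$. Let $k_0$ be its fixed field. The simple group $P_0=g\,\PSL_3(k_0)\,g^{-1}$ commutes with $C_0$, and $P_0\times C_0$ is an open subgroup. Its intersection with $\Gamma$ is the graph of a homomorphism $\chi:P_1\to C_0$, for some subgroup $P_1\subseteq P_0$. The covolume of this intersection in $P_0\times C_0$ is at most $V$, that is,
$$[P_0:P_1]\le V\,[C:C_0].$$
It suffices to find $C_0$ such that $P_1=P_0$ and $\chi$ is trivial.

If the fixed field of $C$ is infinite, then $P_0$ is an infinite simple group. It has no proper subgroup of finite index, and no nontrivial homomorphism to the profinite group $C_0$. So any $C_0$ works.

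If the fixed field of $C$ is finite, then $k$ is its algebraic closure and $C\cong\widehat{\bZ}$ is its absolute Galois group. We have $k_0=\bF_q$ with $[C:C_0]\le\log_2q$, and $q\to\infty$ as $C_0$ shrinks. Proper subgroups of $\PSL_3(\bF_q)$ have index at least $q^2+q+1$ \cite[Table~5.2.A]{KL}. So $P_1=P_0$ for $C_0$ small, and $\chi$ is trivial because $C_0$ is abelian.

We have shown that $G\subseteq\Gamma$. Thus $\Gamma=G\rtimes(\Gamma\cap C)$, and $\Gamma\cap C$ is finite. By the Artin--Schreier theorem, a finite subgroup of $\Aut(k)$ has order at most $2$, and is trivial in positive characteristic.
\end{proof}

Measure equivalent groups always admit a coupling that is ergodic for the product action \cite[Section~2]{Fu1}. So the next statement implies Theorem~\ref{intro:superrigid}.

\begin{theo}\label{theo:superrigid}
Let $\Sigma$ be an ergodic coupling of $G=\Cr(k)$ and a countable group $\Lambda$. There are a subgroup $C\subseteq\Aut(k)$ of order at most $2$, a surjective homomorphism $\rho:\Lambda\to G\rtimes C$ with finite kernel, and a Borel map $\Phi:\Sigma\to G\rtimes C$ satisfying \eqref{eq:Phi}.
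\end{theo}

\begin{proof}
By Theorem~\ref{theo:couplings} and Lemma~\ref{lemma:icc}, we can apply Theorem~\ref{theo:furman} with $\mathbb{G}=\Aut(K)$. Let $\bar\rho$ and $\bar\Phi$ be the compositions of $\rho$ and $\Phi$ with the restriction map $\Aut(K)\to\Aut(k)$. The map $\bar\Phi$ is $G$-invariant. It sends the measure on $\Sigma/G$ to a finite measure $\nu$ on $\Aut(k)$, invariant under right multiplication by $\bar\rho(\Lambda)$.

Given $a\in k$, choose $b\in k$ such that $\nu\{\alpha:\alpha(a)=b\}>0$. As $a'$ ranges over the orbit $\bar\rho(\Lambda)a$, the sets $\{\alpha:\alpha(a')=b\}$ are disjoint and have the same positive measure. So all orbits of $\bar\rho(\Lambda)$ in $k$ are finite, and its closure $C$ is compact. By ergodicity, $\bar\Phi$ takes its values in a single coset $\alpha_0C$. Replace $\Phi$ by $\Phi\alpha_0^{-1}$, and conjugate $\rho$ and $C$ by $\alpha_0$. Now $\Phi$ and $\rho$ take their values in $G\rtimes C$.

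The measure $\nu$ on $C$ is invariant under a dense subgroup, so it is a Haar measure. Hence $\Phi_*m$ is a Haar measure on $G\rtimes C$. The group $\rho^{-1}(C)$ preserves the set $\Phi^{-1}(C)$, which has finite positive measure, and acts on it with a fundamental domain. So $\rho^{-1}(C)$ is finite: the kernel of $\rho$ is finite and its image is discrete. The preimage under $\Phi$ of a fundamental domain for $\rho(\Lambda)$ has measure $|\ker\rho|\cdot m(\Sigma/\Lambda)<\infty$, so $\rho(\Lambda)$ is a lattice.

By Lemma~\ref{lemma:lattice}, $\rho(\Lambda)$ contains $G$ with index at most $2$. Thus $\bar\rho(\Lambda)$ has order at most $2$, and equals its closure $C$.
\end{proof}

\subsection{Orbit equivalence rigidity}

The following is the precise form of Theorem~\ref{intro:oe}.

\begin{theo}\label{theo:oe}
Let $G=\Cr(k)\actson X$ and $\Lambda\actson Y$ be stably orbit equivalent free ergodic measure-preserving actions of countable groups on standard probability spaces. Then there are a subgroup $\Lambda_0\subseteq\Lambda$ of index at most $2$, a finite normal subgroup $F\subseteq\Lambda_0$, and an action $\Lambda_0\actson Y_0$, such that
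\begin{enumerate}
\item $\Lambda\actson Y$ is induced from $\Lambda_0\actson Y_0$, and
\item $\Lambda_0/F\actson Y_0/F$ is conjugate to $G\actson X$.
\end{enumerate}
If $\Lambda=\Cr(k')$, the two actions are conjugate and the compression constant is $1$.
\end{theo}

\begin{proof}
By \cite[Section~3]{Fu2}, the stable orbit equivalence gives an ergodic coupling $\Sigma$ with $\Sigma/\Lambda\cong X$ and $\Sigma/G\cong Y$, in which the ratio of the two covolumes is the compression constant. Take $C,\rho,\Phi$ from Theorem~\ref{theo:superrigid}. Put $F=\ker\rho$, $\Lambda_0=\rho^{-1}(G)$ and $Y_0=\Phi^{-1}(1)$, and let $\Lambda_0$ act on $Y_0$ through $\lambda\mapsto(\rho(\lambda),\lambda)$.

The set $Y_0$ embeds in $\Sigma/G$ as a fiber of the equivariant map $\Sigma/G\to C\cong\Lambda/\Lambda_0$. This gives the first assertion. As $\rho$ is surjective, the projection $Y_0/F\to\Sigma/\Lambda$ is an isomorphism. It is equivariant with respect to $\rho:\Lambda_0/F\to G$, which gives the second assertion.

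Finally, $\Cr(k')$ has no nontrivial finite normal subgroup, by Lemma~\ref{lemma:icc}. It has no subgroup of index $2$, as it is generated by infinite simple groups. So if $\Lambda=\Cr(k')$, then $\rho$ is an isomorphism onto $G$, and $Y_0$ is a fundamental domain for both groups.
\end{proof}

\end{document}
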